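# The critical spatial regularity of the noise in stochastic conservation laws is 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak-in-time entropy solutions of $du+\operatorname{div}F(u)\,dt=\sigma(t,x,u)\,dW$ exist, are unique and have continuous paths, in every dimension, when $\sigma$ has one quarter of a derivative in $x$ in the $L^2$ sense. The best previous condition known to us is Hölder continuity with exponent greater than $1/2$. We also prove that $1/4$ is optimal. For every $\alpha<1/4$ and $d\ge3$, there are a $C^2$ flux and a predictable additive noise coefficient, bounded in $C^\alpha$, for which the zero initial datum has two entropy solutions.

## 1. Introduction

Let $D=\mathbb R^d$ or $\mathbb T^d$, and let $W$ be a sequence of independent Brownian motions on a filtered probability space satisfying the usual conditions. We study
$$
du+\operatorname{div}F(u)\,dt=\sigma(t,x,u)\cdot dW,\qquad u(0)=u_0,\qquad 0<t<T. \tag{1}
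$$
The coefficient $\sigma(\omega,t,x,r)\in\ell^2$ is jointly measurable and predictable.

**Definition.** An *entropy solution* is a predictable function $u$ with the following two properties. First, $\operatorname{ess\,sup}_t\mathbb E\|u(t)\|_p^p<\infty$ for $2\le p<\infty$. Second, almost surely,
$$
\int\eta(u_0)\varphi(0)\,dx+\iint\Big[\eta(u)\partial_t\varphi+Q(u)\cdot\nabla\varphi+\tfrac12\eta''(u)|\sigma(u)|^2\varphi\Big]dx\,dt+\iint\eta'(u)\varphi\,\sigma(u)\,dx\cdot dW\ge0 \tag{2}
$$
whenever $0\le\varphi\in C_c^\infty([0,T)\times D)$, $\eta$ is smooth and convex, $\eta''$ has compact support, and $Q'=\eta'F'$.

This is the weak-in-time formulation of Biswas and Majee [4], without their additional strong entropy condition.

### Known results

Following Feng and Nualart [13], Biswas and Majee assume that $\sigma$ is Lipschitz in $(x,u)$. They prove uniqueness when one of the two solutions is a strong entropy solution, and existence for $d=1$ and nondegenerate flux.

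Multidimensional theories are due to Debussche and Vovelle [11], Chen, Ding and Karlsen [6], and Bauzet, Vallet and Wittbold [3]. On the torus, the revised version of [11] removes the strong entropy condition and gives path continuity, assuming
$$
|\sigma(x,r)-\sigma(y,s)|^2\le C\big(|x-y|^2+|r-s|\varpi(|r-s|)\big),\qquad \varpi(0+)=0.
$$

For general fluxes, the weakest spatial hypothesis we know is that of Karlsen and Storrøsten [15]: Hölder continuity in $x$ with exponent $\alpha>1/2$. The same threshold appears for porous medium equations of order at least two in Dareiotis, Gerencsér and Gess [9].

The threshold comes from doubling variables at scale $\delta$ in $x$ and $\varepsilon$ in $u$. The usual error bound is $\varepsilon/\delta+\delta^{2\alpha}/\varepsilon$, which can be made small only if $\alpha>1/2$. Chen and Pang [7] also point to this competition between the two variables as an obstacle. We know of no earlier result showing that any spatial regularity of $\sigma$ is necessary.

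### New results

We assume that $u_0$ is $\mathcal F_0$-measurable with $\mathbb E\|u_0\|_p^p<\infty$ for $2\le p<\infty$, and make the following hypotheses.

- **(F)** $F\in C^2(\mathbb R;\mathbb R^d)$ and $|F''(r)|\le K(1+|r|)^q$ for some $q\ge0$.
- **(S1)** $|\sigma(t,x,r)|\le g(t,x)+K|r|$, where $\mathbb E\big(\int_0^T\|g(t)\|_p^2dt\big)^{p/2}<\infty$ for $2\le p<\infty$.
- **(S2)** $|\sigma(t,x,r)-\sigma(t,x,s)|^2\le|r-s|\varpi(|r-s|)$ for $|r-s|\le1$, where $\varpi$ is nondecreasing and $\varpi(0+)=0$.
- **(S3)** $|\sigma(t,x+z,r)-\sigma(t,x,r)|\le h_z(t,x)+\kappa(z)(1+|r|)$, where
$$
\kappa(z)^2+\mathbb E\int_0^T\|h_z(t)\|_2^2\,dt=o(|z|^{1/2})\qquad\text{as }z\to0 .
$$

The functions $g$ and $h_z$ may be random, while $K,\varpi,\kappa$ are deterministic.

**Theorem 1.** *Under these hypotheses, for every $d\ge1$, equation (1) has a unique entropy solution. It has a version with paths in $C([0,T];L^1_{\rm loc}(D))$. Solutions with data $u_0,u_0'$ satisfy*
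$$
\mathbb E\|(u(t)-u'(t))_+\|_1\le\mathbb E\|(u_0-u_0')_+\|_1,\qquad 0\le t\le T. \tag{3}
$$

These hypotheses are implied by those of [4]. Condition (S3) also allows:

- Hölder continuity in $x$ with any exponent $\alpha>1/4$;
- additive coefficients in $L^2(\Omega\times(0,T);H^{1/4})$, by Plancherel's theorem and dominated convergence;
- discontinuous coefficients such as $\mathbf 1_O(x)b(u)$, with $O$ a bounded smooth domain and $b$ bounded and Lipschitz.

**Theorem 2.** *Let $d\ge3$ and $0<\alpha<1/4$. There exist a flux $F\in C^2$ with $F',F''$ bounded, a time $T>0$, a stochastic basis with a one-dimensional Brownian motion $W$, and a coefficient $\sigma(\omega,t,x)$ with the following properties.*

1. *The coefficient is predictable for the filtration of $W$, is supported in a fixed compact subset of $D$, and satisfies $\sup_{\omega,t}\|\sigma(\omega,t,\cdot)\|_{C^\alpha}<\infty$.*
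2. *The problem $du+\operatorname{div}F(u)\,dt=\sigma\,dW$, $u(0)=0$, has two entropy solutions with different laws.*

Thus Theorem 1 becomes false if the exponent $1/2$ in (S3) is replaced by any smaller number. The counterexample uses a specially constructed flux and a random, time-dependent coefficient. We do not claim optimality for $d\le2$, for particular fluxes, or for deterministic coefficients.

Theorem 1 rests on a cancellation that improves the flux error from $\varepsilon/\delta$ to $\varepsilon^2/\delta$. For Theorem 2, we show that an oscillating kick, followed by shock dissipation, transports a small profile along a prescribed velocity field *regardless of the sign of the kick*. A martingale can therefore separate positive from negative mass, starting at infinitely small scales. The cascade is in the spirit of the examples of Aizenman [1] and Depauw [12] for linear transport.

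## 2. Proof of Theorem 1

A *generalized solution* is a predictable Young measure $\nu_{t,x}$ satisfying the definition with every function of $u$ replaced by its $\nu$-average. The initial term is unchanged.

Let $\psi_\varepsilon$ and $\varrho_\delta$ be standard **even** mollifiers on $\mathbb R$ and $\mathbb R^d$, and set $\Psi_\varepsilon=\psi_\varepsilon*(\cdot)_+$. Let $w=1$ on the torus and $w(x)=\exp(-\sqrt{1+|x|^2}/R)$ on $\mathbb R^d$, so that $|\nabla w|\le w/R$. Define
$$
H_\varepsilon(r,s)=\int_{-\infty}^r\!\int_s^\infty(F'(\xi)-F'(\zeta))\psi_\varepsilon(\xi-\zeta)\,d\zeta\,d\xi,\qquad
P_\varepsilon(r,s)=\int_{-\infty}^r\Psi_\varepsilon'(\xi-s)F'(\xi)\,d\xi .
$$

Given generalized solutions $\nu,\nu'$, write $\langle\cdot\rangle$ for integration against $\nu_{t,x}(d\xi)\nu'_{t,y}(d\zeta)$. With all integrals taken over $(x,y)$, put
$$
\begin{aligned}
Y_t&=\iint\langle\Psi_\varepsilon(\xi-\zeta)\rangle\,\varrho_\delta(x-y)w(x),\\
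I_1&=\iint\langle H_\varepsilon(\xi,\zeta)\rangle\cdot\nabla\varrho_\delta(x-y)\,w(x),\\
I_2&=\tfrac12\iint\big\langle\psi_\varepsilon(\xi-\zeta)|\sigma(t,x,\xi)-\sigma(t,y,\zeta)|^2\big\rangle\,\varrho_\delta(x-y)w(x),\\
I_3&=\iint\langle P_\varepsilon(\xi,\zeta)\rangle\cdot\nabla w(x)\,\varrho_\delta(x-y).
\end{aligned}
$$
The value $Y_0$ is computed from the initial data. The next lemma is a weighted, pathwise form of the doubling inequality of [11], and we follow their proof.

**Lemma 3.** *There is a continuous martingale $M$ with $M_0=0$ such that, almost surely, for almost every $t$,*
$$
Y_t\le Y_0+M_t+\int_0^t(I_1+I_2+I_3)\,ds .
$$

*Proof.* The left side of (2) is linear in $\eta$, vanishes for affine $\eta$, and is nonnegative when $\eta'',\varphi\ge0$. Using countable dense families, we can therefore write it as $\int\varphi(t,x)\eta''(\xi)\,dm$ for an adapted nonnegative random Radon measure $m$. Taking expectations and letting $\eta''\uparrow1$ gives $\mathbb E\,m([0,t]\times C\times\mathbb R)<\infty$ for $t<T$ and compact $C\subset D$.

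Set $f(t,x,\xi)=\nu_{t,x}((\xi,\infty))$. For $\chi\in C_c^\infty(D\times\mathbb R)$ and almost every $t$,
$$
\begin{aligned}
(f_t,\chi)={}&(\mathbf 1_{u_0>\xi},\chi)+\int_0^t\Big[(f,F'(\xi)\cdot\nabla\chi)+\tfrac12(\nu,|\sigma|^2\partial_\xi\chi)\Big]ds\\
&+\int_0^t(\nu,\sigma\chi)\cdot dW-\int_{[0,t]\times D\times\mathbb R}\partial_\xi\chi\,dm .
\end{aligned}
$$
The right side defines a weak-* càdlàg version of $f$. Its values and left limits lie in $[0,1]$ and are nonincreasing in $\xi$. Define $f',m'$ from $\nu'$ in the same way.

Apply the semimartingale product rule to $(f_t,\chi)(1-f'_t,\chi')$. By density, extend the resulting identity from $\chi\otimes\chi'$ to all $\Phi(x,\xi,y,\zeta)\in C_c^\infty$. Take
$$
\Phi=\varrho_\delta(x-y)\,w(x)\,\psi_\varepsilon(\xi-\zeta)\,\chi_0(\xi/L),
$$
where $\chi_0\ge0$ is a cutoff equal to $1$ near $0$, and $w$ is temporarily replaced by a compactly supported nonnegative weight.

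We may replace $\partial_\xi\Phi$ by $-\partial_\zeta\Phi$, and conversely. The error is $O(1/L)$ in $L^1(\Omega)$, by (S1) and the bounds on $m,m'$. The terms are then as follows.

- The measure terms, including the product of the jumps, are
$$
-\int\partial_\xi\Phi\,(1-f'_s)\,dy\,d\zeta\,dm+\int\partial_\zeta\Phi\,f_{s-}\,dx\,d\xi\,dm'.
$$
After the replacement, both are nonpositive by monotonicity of $f$ and $f'$.
- After the replacement and an integration by parts, the Itô corrections give $\frac12\Phi\big(|\sigma(x,\xi)|^2+|\sigma(y,\zeta)|^2\big)$, integrated against $\nu\otimes\nu'$. The covariation gives $-\Phi\,\sigma(x,\xi)\cdot\sigma(y,\zeta)$. Together they yield $I_2$.
- The transport terms yield $I_1+I_3$.

Let $L\to\infty$, then remove the cutoff from $w$. The moment bounds and Itô's isometry justify both limits. ∎

**Lemma 4.** *For $\varepsilon\le1$, we have $|H_\varepsilon(r,s)|\le C\varepsilon^2(1+|r|+|s|)^q$.*

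*Proof.* Substitute $\xi=\zeta+a$, integrate in $\zeta$, and use Taylor's formula:
$$
\begin{aligned}
H_\varepsilon(r,s)&=\int_{a<r-s}\psi_\varepsilon(a)\big[F(r)-F(r-a)-F(s+a)+F(s)\big]\,da\\
&=(F'(r)-F'(s))\int_{a<r-s}a\,\psi_\varepsilon(a)\,da+O\big(\varepsilon^2(1+|r|+|s|)^q\big).
\end{aligned}
$$
If $|r-s|\ge\varepsilon$, the last integral vanishes, because $\psi_\varepsilon$ is even and supported in $[-\varepsilon,\varepsilon]$. If $|r-s|<\varepsilon$, its absolute value is at most $\varepsilon$, and $|F'(r)-F'(s)|\le C\varepsilon(1+|r|+|s|)^q$. ∎

**Comparison.** Choose a positive function $\gamma(\delta)\to0$ such that the quantity in (S3) is at most $\delta^{1/2}\gamma(\delta)^3$ for $|z|\le\delta$. Set $\varepsilon=\delta^{1/2}\gamma(\delta)$. Lemma 4, (S2) and (S3) give
$$
\mathbb E\int_0^T(|I_1|+|I_2|)\,dt\le C_R\Big(\frac{\varepsilon^2}{\delta}+\frac{\delta^{1/2}\gamma^3}{\varepsilon}+\varpi(\varepsilon)\Big)=C_R\big(2\gamma^2+\varpi(\varepsilon)\big)\longrightarrow0 . \tag{4}
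$$

Moreover, $P_\varepsilon(r,s)$ differs from $P(r,s)=\mathbf 1_{r>s}(F(r)-F(s))$ by at most $C\varepsilon(1+|r|+|s|)^{q+1}$, and
$$
|P(r,s)|\le|F'(0)|(r-s)_++C\big(r^2+s^2+|r|^{q+2}+|s|^{q+2}\big).
$$
Take expectations in Lemma 3 and let $\delta\to0$. The terms $Y$ and $I_3$ converge by continuity of translations, applied to the quantile functions of $\nu$ and $\nu'$. For
$$
Z(t)=\mathbb E\int w(x)\iint(\xi-\zeta)_+\,\nu_{t,x}(d\xi)\,\nu'_{t,x}(d\zeta)\,dx
$$
we obtain, for almost every $t$ and with $C$ independent of $R$,
$$
Z(t)\le\mathbb E\|(u_0-u_0')_+\|_1+\frac{|F'(0)|}R\int_0^tZ(s)\,ds+\frac CR .
$$
Gronwall's lemma and $R\to\infty$ give the generalized version of (3) for almost every $t$. Taking $\nu'=\nu$ shows that every generalized solution is a Dirac mass almost everywhere, and hence an entropy solution. Uniqueness also follows.

**Existence.** Let $F_n(0)=F(0)$ and $F_n'(r)=F'(\max(-n,\min(r,n)))$. Let $\sigma_n$ be the piecewise linear interpolation of $\sigma$ in $r$ on the grid $n^{-1}\mathbb Z$. Then $\sigma_n$ is Lipschitz in $r$, satisfies (S1), and converges uniformly to $\sigma$. The equation
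$$
du_n+\operatorname{div}F_n(u_n)\,dt=n^{-1}\Delta u_n\,dt+\sigma_n(u_n)\cdot dW,\qquad u_n(0)=u_0,
$$
has a variational solution [18]. In Itô's formula for $\|u_n\|_p^p$ [17], the flux term vanishes and the viscous term is nonpositive. The Burkholder–Davis–Gundy, Young and Gronwall inequalities then give
$$
\mathbb E\sup_t\|u_n(t)\|_p^p\le C_p\,\mathbb E\Big[\|u_0\|_p^p+\Big(\int_0^T\|g\|_p^2\,dt\Big)^{p/2}\Big]. \tag{5}
$$
Itô's formula also gives (2) for $(u_n,F_n,\sigma_n)$, with the extra term $n^{-1}\iint\eta(u_n)\Delta\varphi$.

A subsequence generates a predictable Young measure [2], which inherits the moment bounds. By (5) and (S1), the Lebesgue integrals in (2) converge weakly in $L^1(\Omega)$. The stochastic integrands converge weakly in $L^2(\Omega\times(0,T);\ell^2)$, so their integrals converge weakly in $L^2(\Omega)$. The limit is a generalized solution, and therefore an entropy solution.

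**Continuity.** Take $\nu=\nu'=\delta_u$. Then $\mathbb EY_0\to0$, and $\mathbb E\int|I_3|\,dt\to0$ because $P(r,r)=0$. By Lemma 3, $Y$ is dominated by the continuous nonnegative submartingale $Y_0+M_t+\int_0^t\sum_j|I_j|\,ds$. Doob's inequality and (4) show that $\operatorname{ess\,sup}_tY_t\to0$ in probability. Since $\varrho_\delta$ is even, it follows that
$$
\operatorname*{ess\,sup}_t\|u(t)-\varrho_\delta*u(t)\|_{L^1(C)}\to0\quad\text{in probability, for every compact }C.
$$
By the weak form of (1), each $\varrho_\delta*u$ has a continuous version. A subsequence of these versions converges almost surely, uniformly in time, to a continuous version of $u$. Fatou's lemma extends (3) to every $t$. This proves Theorem 1. ∎

## 3. The flux and the effect of one kick

We now prove Theorem 2, with notation independent of Section 2. Until §5.5 we work on $\mathbb T^3$ and write $x=(y,z)\in\mathbb T^2\times\mathbb T$.

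### 3.1. Parameters and flux

Fix a positive integer $k$ such that
$$
(\tfrac12-2\alpha)k^2\ge15k+32, \tag{6}
$$
and put $\beta=5/k$. For each generation $n\ge1$, define
$$
\lambda=2^{-n},\quad\varepsilon=\lambda^{k^2},\quad\mu=\lambda^{5k}\varepsilon,\quad\theta=\lambda^8,\quad\delta=\frac{\theta^3\mu^3}{\varepsilon},\quad\ell=\theta^4\mu^2,\quad\tau=\lambda^5\mu,\quad N=\lambda^{-10}.
$$
We add the subscript $n$ when needed. These parameters satisfy
$$
\mu=\varepsilon^{1+\beta},\qquad\frac\mu\varepsilon\le\theta,\qquad\frac\ell\varepsilon=\frac{\theta\delta}\mu,\qquad\mu^{2+\beta}=\lambda\delta,\qquad N\theta^2\mu=\lambda\tau. \tag{7}
$$
The ratios
$$
M=\delta_n/\delta_{n+1}=2^{2k^2+15k+24},\qquad B=\tau_n/\tau_{n+1}=2^{k^2+5k+5}
$$
do not depend on $n$, and $M\ge B^2$.

The noise will use generations $n\ge n_0$, with $n_0$ large. Constants in $\lesssim$, and the exponent in $n^C$, depend only on $\alpha$ and $k$. In particular they do not depend on $n$ or $n_0$.

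Choose an even $C^2$ function $g$, piecewise polynomial of degree at most five, with $g(r)=r^2/2$ on $[-1,1]$ and $g=0$ outside $(-2,2)$. For $|u|\le1$, set
$$
G(u)=(u^7,u^9)+\operatorname{sgn}(u)\sum_{n\ge1}\sum_{i=1}^2\lambda_n\mu_n^2\,g\Big(\frac{|u|-i\varepsilon_n}{\mu_n}\Big)e_i,\qquad F(u)=\big(G(u),\tfrac12u^2\big).
$$
The summands have disjoint supports, and their second derivatives are $O(\lambda_n)$. Hence $G$ is $C^2$, and
$$
|G(u)|\lesssim|u|^{2+2\beta},\qquad|G'(u)|\lesssim|u|^{1+\beta}. \tag{8}
$$
Let $\vartheta(u)=u$ for $|u|\le1$ and $\vartheta(u)=\operatorname{sgn}(u)(1+\arctan(|u|-1))$ otherwise. For $|u|>1$, put $F=(\vartheta^7,\vartheta^9,\vartheta^2/2)$.

Then $F$ is $C^2$ with $F',F''$ bounded. Its first two components are odd and its third is even. Moreover,
$$
\text{no nontrivial linear combination of }u,F_1(u),F_2(u),F_3(u)\text{ is constant on an interval.} \tag{9}
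$$
Inside $[-1,1]$, this follows by comparing degrees on a subinterval where $F$ is polynomial. Outside, analyticity and boundedness of $\vartheta$ force the coefficient of $u$ to vanish, and we again compare degrees.

### 3.2. One kick

Let $S_t$ be the entropy solution semigroup of $\partial_tu+\operatorname{div}F(u)=0$. We use the following consequence of Kružkov's doubling argument [16, 5]. Suppose $U\in C([0,t];L^1)$ is bounded and
$$
\partial_t|U-\kappa|+\operatorname{div}\big(\operatorname{sgn}(U-\kappa)(F(U)-F(\kappa))\big)\le\mathcal R\qquad\text{for all }\kappa\in\mathbb R,
$$
where the *residual* $\mathcal R$ is a finite nonnegative measure independent of $\kappa$. Then
$$
\|U(t)-S_tU(0)\|_1\le\mathcal R((0,t)\times\mathbb T^3). \tag{10}
$$

Fix a large $n$ and $i\in\{1,2\}$. Put $c=i\varepsilon$ and $h=\ell/c$, so that $h\mu/\delta=\theta/i$. Let $\operatorname{sq}(z)$ be the $2\ell$-periodic function equal to $-\operatorname{sgn}z$ on $(-\ell,\ell)$.

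**Lemma 5.** *Let $A\subset\mathbb T^2$ be a finite union of closed squares with perimeter at most $8B^2\theta/\delta$. Let $\rho,b\in C^\infty(\mathbb T^2)$ vanish near $\partial A$, with $b$ supported in $A$. Assume*
$$
|\nabla^j\rho|,\,|\nabla^jb|\le\tfrac14\mu\delta^{-j}\ \text{ on }A\quad(j=0,1,2),\qquad|\rho|,\,|\operatorname{div}G(\rho)|\le1\ \text{ off }A.
$$
*Set $\phi_0(y,z)=(c+b(y))\mathbf 1_A(y)\operatorname{sq}(z)$. If $\theta^2\mu/(8B)\le t_*\le\theta^2\mu$, then for either sign,*
$$
\Big\|S_{t_*}(\rho\pm\phi_0)-\Big(\rho-\frac{\lambda h}2\,\partial_i(b\rho)\Big)\Big\|_1\lesssim\theta^2\mu .
$$

*Proof.* Translation by $\ell$ in $z$ exchanges the two signs, so take the plus sign. We construct $U$ with $U(0)=\rho+\phi_0$ and apply (10). Off $A$ we let $U=\rho$, which has residual at most $t_*$.

*First stage: $0\le t\le2h$ and $y\in A$.* Put
$$
r_\pm=b\pm\rho,\qquad p_\pm=\pm\big(c+r_\pm-t\lambda r_\pm\partial_ir_\pm\big).
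$$
Then
$$
|p_\pm\mp c|\le\mu,\qquad|\nabla p_\pm|\lesssim\mu/\delta,\qquad|\partial_tp_\pm|\lesssim\mu^2/\delta,\qquad\partial_t(p_++p_-)=-2\lambda\,\partial_i(b\rho).
$$
Define $U$, $2\ell$-periodically in $z$, by
$$
U=\begin{cases}\min\{(z+\ell)/t,\ p_+\},&-\ell<z<s(t,y),\\ \max\{(z-\ell)/t,\ p_-\},&s(t,y)<z<\ell,\end{cases}
$$
where $s(0,y)=0$ and
$$
\partial_ts=\tfrac12\Big[\min\{(s+\ell)/t,\ p_+\}+\max\{(s-\ell)/t,\ p_-\}\Big]. \tag{11}
$$
Thus $U$ consists of rarefaction fans, plateaus of heights $p_\pm$, and downward jumps moving at the Burgers shock speed.

While $|s|\le\ell/4$, the right side of (11) equals $(p_++p_-)/2$ for $t\le h/2$. It is therefore $2/h$-Lipschitz in $s$ for all $t$. It is also $1$-Lipschitz in $p_\pm$, and it vanishes when $s=0$ and $p_\pm=\pm c$. Gronwall's lemma gives
$$
|s|\lesssim\mu h\ll\ell,\qquad|\nabla s|\lesssim h\mu/\delta\le\theta. \tag{12}
$$

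The plateau lengths are $L_+=(\ell+s-tp_+)_+$ and $L_-=(\ell-s+tp_-)_+$. Both equal $(\ell-ct)_++O(\mu h)$, and both vanish at $t=2h$. At that time the $z$-mean of $U$ is $m(y)=s(2h,y)/(2h)$. By (12), $|m|\lesssim\mu$ and $|\nabla m|\lesssim\mu/\delta$.

The distribution $\partial_tU+\partial_z(U^2/2)$ equals $\partial_tp_\pm$ on the plateaus and vanishes elsewhere. Since $\int_0^{2h}(\ell-ct)_+dt=\ell h/2$, we get
$$
m=\rho+\frac1{2\ell}\int_0^{2h}(L_+\partial_tp_++L_-\partial_tp_-)\,dt=\rho-\frac{\lambda h}2\,\partial_i(b\rho)+O(\theta\mu^2/\varepsilon). \tag{13}
$$

*Second stage: $2h\le t\le t_*$ and $y\in A$.* Continue $U$ as the periodic sawtooth
$$
U=(z+\ell)/t\qquad\text{for }m(y)t-2\ell<z<m(y)t.
$$
Its shock is at $s=mt$, with traces $m\pm\ell/t$. At the final time, $|U-m|\le\ell/t_*\lesssim\theta^2\mu$. By (13) and $\mu/\varepsilon\le\theta$, the function $U(t_*)$ is within $O(\theta^2\mu)$ of the claimed profile.

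*The residual.* In the fans, $U$ is locally independent of $y$ and solves the full equation. Three contributions remain.

(a) *Plateaus.* Here $G(p_\pm)=(p_\pm^7,p_\pm^9)\pm\frac\lambda2(|p_\pm|-c)^2e_i$. The function $|p_\pm|-c$ differs from $r_\pm$ by $O(\theta\mu)$, and its gradient differs from $\nabla r_\pm$ by $O(\theta\mu/\delta)$. Hence
$$
|\partial_tp_\pm+\operatorname{div}G(p_\pm)|\lesssim\theta\mu^2/\delta+\varepsilon^6\mu/\delta\lesssim\theta\mu^2/\delta .
$$
Over time $2h$ this contributes $O(\theta^2\mu)$.

(b) *Shocks.* The jumps are admissible Burgers shocks, so the $t$- and $z$-derivatives together give nonpositive entropy production. The $y$-derivatives contribute at most $2|\nabla s|\operatorname{osc}G\,dt\,dy$ per shock, where the oscillation is taken between the two traces. There are $1/(2\ell)$ shocks.

In the first stage, $\operatorname{osc}G\lesssim\varepsilon^{2+2\beta}=\mu^2$. By (12), the total is $\lesssim\ell^{-1}h\theta\mu^2\lesssim\theta^2\mu$.

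In the second stage, use the first bound of (8) when $\ell/t\ge\mu$ and the second otherwise. This gives $\operatorname{osc}G\lesssim(\ell/t)\big[(\ell/t)^{1+2\beta}+\mu^{1+\beta}\big]$. Since $|\nabla s|\lesssim t\mu/\delta$, the total is at most a constant times
$$
\frac\mu\delta\int_{2h}^{t_*}\big[(\ell/t)^{1+2\beta}+\mu^{1+\beta}\big]dt\lesssim\frac{\mu h}\delta\,\varepsilon^{1+2\beta}+\frac{\mu^{2+\beta}}{\delta}\,t_*\le\frac{\theta\mu^2}\varepsilon+\lambda t_*\lesssim\theta^2\mu .
$$

(c) *The surface $\partial A\times\mathbb T$.* The outer trace is zero, and the inner trace has absolute value at most $\min(c,\ell/t)$. The contribution is at most a constant times
$$
\frac\theta\delta\int_0^\infty\min(c,\ell/t)^{2+2\beta}\,dt\lesssim\frac{\theta h\mu^2}\delta\le\theta^2\mu .
$$
The lemma follows from (10). ∎

## 4. A cascade of profiles

### 4.1. Geometry

Tile $\mathbb T^2$ by squares of side $\delta_{n_0}$. These form generation $n_0$. From each square of generation $n$, remove the central cross whose arms have relative width $n^{-2}$. Divide each of the four remaining squares into $(M/2)^2$ equal closed squares. These form generation $n+1$.

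Since $\prod_{j\ge2}(1-j^{-2})=1/2$, the squares of generation $n$ have side between $\delta_n/2$ and $\delta_n$, and total area at least $1/4$.

Identify each square of generation $n$ with $[0,1]^2$. Place a nonnegative bump in the disc of radius $n^{-2}/4$ about $(\frac12,\frac13)$, and its negative in the corresponding disc about $(\frac12,\frac23)$. Use dilates of one fixed smooth bump. Let $\pi_n$ be the sum over all these squares, normalized by
$$
\int(\pi_n)_+=\int(\pi_n)_-=1 .
$$
Then $|\nabla^j\pi_n|\lesssim n^C\delta_n^{-j}$ for $j\le3$. The support of $\pi_n$ is at distance at least $n^{-2}\delta_n/8$ from the squares of generation $n+1$. In particular, the $\pi_n$ have disjoint supports.

In the unit coordinates of a square of generation $n$, the bumps of $\pi_n$ and $\pi_{n+1}$ shrink, as $n\to\infty$, to finitely many distinct interior points. The positive bumps shrink to
$$
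\big(\tfrac12,\tfrac13\big)\qquad\text{and}\qquad M^{-1}\big(a+\tfrac12,\ a'+\tfrac13\big),\quad a,a'\in\{0,\dots,M-1\}.
$$
For the negative bumps, replace $\frac13$ by $\frac23$.

Join the positive points by a simple arc and the negative points by a disjoint simple arc. Thickening these arcs gives fixed smooth connected domains $O_+,O_-$ with disjoint closures in $(0,1)^2$. For large $n_0$ and all $n\ge n_0$, they contain the supports of the positive and negative bumps, respectively.

Fix $\chi\in C_c^\infty((0,1)^2)$ with $\chi=\pm1$ on $O_\pm$, and let $\chi_n$ be the sum of its copies in the squares of generation $n$. Also fix a nonnegative bump in $O_+$ and a nonpositive bump in $O_-$. Let $\tilde\pi_n$ be the sum of their copies, normalized like $\pi_n$. The functions $\tilde\pi_n$ are bounded uniformly in $n$ and have mean zero on every square of generation $n$.

### 4.2. Schedule

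Put $T=2\tau_{n_0}$. The only time interval of generation $n_0$ is $[0,\tau_{n_0}]$. Divide each interval of generation $n$, of length $t_n$, into $B$ equal blocks. The first part of each block, of length $t_{n+1}=(1-\lambda_n)t_n/B$, is an interval of generation $n+1$. The rest of the block is a *slot* of generation $n$.

Thus $\tau_n/2\le t_n\le\tau_n$. All slots are disjoint, and there are $B\tau_{n_0}/\tau_n$ slots of generation $n$.

Fix a truncation level $L\ge n_0$. At this level, the symbol $\pi_{L+1}$ will mean $\tilde\pi_L$. We prescribe a deterministic target profile, starting from zero, by two rules.

- During each interval of generation $L+1$, add $\tau_{L+1}\tilde\pi_L$ at a constant rate.
- During each slot of generation $n\le L$, replace $\tau_{n+1}\pi_{n+1}$ by $\tau_{n+1}\pi_n$.

By induction, each interval of generation $n$ adds $\tau_n\pi_n$. The profile on $[\tau_{n_0},T]$ is therefore $\tau_{n_0}\pi_{n_0}$, for every $L$.

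The first rule corresponds to a source $f_L$, equal to $(\tau_{L+1}/t_{L+1})\tilde\pi_L$ on the intervals of generation $L+1$ and zero otherwise. It satisfies
$$
\sup_L\|f_L\|_\infty<\infty,\qquad f_L\overset{*}{\rightharpoonup}0\quad\text{as }L\to\infty. \tag{14}
$$

The coefficient of $\pi_j$ in the profile always lies in $[0,\tau_j]$. By (7) and (8), this component contributes at most $Cj^C\tau_j^{2+\beta}/\delta_j\le Cj^C\lambda_j^{11}$ to $|\operatorname{div}G(\rho)|$. The same bound with $j=L$ holds where $\pi_L$ and $\tilde\pi_L$ overlap. For large $n_0$, the target profile $\rho$ therefore satisfies
$$
|\operatorname{div}G(\rho)|\le\lambda_{n_0}\qquad\text{outside the slots of generations }n_0,\dots,L. \tag{15}
$$

### 4.3. Realizing a slot by kicks

At the start of a slot of generation $n$, the profile is
$$
\rho_{\rm in}=\sum_{j=n_0}^na_j\pi_j+\tau_{n+1}\pi_{n+1},\qquad0\le a_j\le\tau_j .
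$$
We must reach $\rho_{\rm out}=\rho_{\rm in}-\tau_{n+1}(\pi_{n+1}-\pi_n)$. We use the interpolation device of Dacorogna and Moser [8].

On a fixed bounded smooth connected planar domain, every mean-zero $f\in C_c^\infty$ is the divergence of some $J\in C_c^\infty$ with $\|J\|_{C^3}\le C\|f\|_{C^3}$. This follows from Bogovskiĭ's theorem [14, §III.3] and Sobolev embedding. The function $\pi_{n+1}-\pi_n$ has mean zero on each copy of $O_\pm$. We thus obtain a field $J$, supported in these copies, with
$$
\operatorname{div}J=\rho_{\rm in}-\rho_{\rm out},\qquad|\nabla^jJ|\lesssim n^C\tau\delta^{1-j}\quad(j\le3).
$$
Define
$$
\rho^0=\rho_{\rm in}+n^{-2}\tau\chi_n,\qquad\rho^{l+1}=\rho^l-N^{-1}\partial_iJ_i\qquad(0\le l<2N),
$$
where $i=1$ for even $l$ and $i=2$ for odd $l$, with no summation over $i$. Then $\rho^{2N}=\rho_{\rm out}+n^{-2}\tau\chi_n$.

For even $l$, the function $\rho^l-n^{-2}\tau\chi_n$ is a convex combination of $\rho_{\rm in}$ and $\rho_{\rm out}$. Consecutive profiles differ by $O(n^C\tau/N)$. On the copies of $O_\pm$, it follows that
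$$
\pm\rho^l\ge\tfrac12n^{-2}\tau,\qquad|\nabla^j\rho^l|\lesssim n^C\tau\delta^{-j}\quad(j\le2).
$$
We may therefore define the smooth functions
$$
b^l=\frac{2J_i}{N\lambda h\,\rho^l},\qquad\text{so that}\qquad\rho^{l+1}=\rho^l-\frac{\lambda h}2\,\partial_i(b^l\rho^l). \tag{16}
$$
Since $N\lambda h=\delta/(i\lambda\mu)$, they satisfy $|\nabla^jb^l|\lesssim n^C\lambda\mu\delta^{-j}$ for $j\le2$.

It remains to choose $A$. Let $n'$ be the smallest integer $\ge n_0$ with $\tau_{n'}\le\lambda_n\mu_n$; then $n'\le n$. Let $A$ be the union of the squares of generation $n'$. We check the hypotheses of Lemma 5.

*Perimeter.* If $n'=n_0$, then $A=\mathbb T^2$. Otherwise $\tau_n/\tau_{n'}\le B\lambda_n^4$. Since $M\ge B^2$, this gives $\delta_n/\delta_{n'}\le B^2\theta_n$. The perimeter of $A$ is thus at most $8/\delta_{n'}\le8B^2\theta_n/\delta_n$.

*Inside $A$.* Only generations at least $n'$ contribute. Hence $|\nabla^j\rho^l|\lesssim n^C\lambda\mu\delta^{-j}$ for $j\le2$.

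*Outside $A$.* Only generations below $n'$ contribute, and they satisfy the bound in (15). Their supports are at distance at least $n^{-2}\delta_n/8$ from $A$. All other terms of $\rho^l$, and $b^l$, have compact support in the interior of $A$.

Since $n^C\lambda_n\to0$, Lemma 5 applies to every pair $(\rho^l,b^l)$ once $n_0$ is large. For $n<L$, the resulting kicks $\phi_0$ do not depend on $L$.

## 5. Proof of Theorem 2

### 5.1. The noise

Divide each slot of generation $n$ into $2N$ equal steps. By (7), their length lies between $\theta^2\mu/(4B)$ and $\theta^2\mu/(2B)$. Assign to step $l$ the kick $\phi_0$ built from $b^l$ and $A$. Put
$$
r=\theta^2\mu\delta/\varepsilon=\lambda^{2k^2+20k+40},\qquad\iota=r/\varepsilon=\theta^2\mu\,\lambda^{15k+24}.
$$
Let $\phi$ be the convolution of $\phi_0$ with a radial mollifier of radius $r$. It is odd in $z$. Since $\ell\ge\delta$, the total variation of $\phi_0$ is $O(\varepsilon/\delta)$. Therefore
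$$
\|\phi\|_\infty\lesssim\varepsilon,\qquad\|\nabla\phi\|_1\lesssim\varepsilon/\delta,\qquad\|\phi-\phi_0\|_1\lesssim\theta^2\mu,\qquad\|\phi\|_{C^\alpha}\lesssim\varepsilon r^{-\alpha}. \tag{17}
$$

Suppose the step starts at time $t_0$. Let $X_t$ be $(\lambda\iota)^{-1/2}(W_t-W_{t_0})$, stopped when it reaches $\pm1$ or at time $t_0+\iota$, whichever comes first. The Brownian exit-time estimate gives
$$
\mathbb P(|X_{t_0+\iota}|<1)\lesssim e^{-1/\lambda}. \tag{18}
$$
The noise in this step is $\phi\,dX_t$. Its coefficient is $(\lambda\iota)^{-1/2}\phi$ until the stopping time, and zero afterwards. By (6) and (17), the $C^\alpha$ norm of this coefficient is at most a constant times
$$
\lambda^{-1/2}\varepsilon^{3/2}r^{-1/2-\alpha}\le\lambda^{(1/2-2\alpha)k^2-15k-31}\le\lambda .
$$
This is where $\alpha<1/4$ is used.

Let $\sigma_L$ be the coefficient formed from the kicks at truncation level $L$. Let $\sigma$ be formed from all generations, using in generation $n$ the kicks common to all levels $L>n$. Both coefficients vanish at all other times. They are predictable functionals of $W$, are odd in $z$, and satisfy
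$$
\sup_{\omega,t}\|\sigma\|_{C^\alpha}\lesssim\lambda_{n_0},\qquad\sup_{\omega,t}\|\sigma_L-\sigma\|_{C^\alpha}\lesssim\lambda_L . \tag{19}
$$

### 5.2. Approximate solutions follow the cascade

Let $v_L$ be the variational solution of
$$
dv_L+\operatorname{div}F(v_L)\,dt=(\nu\Delta v_L+f_L)\,dt+\sigma_L\,dW,\qquad v_L(0)=0 .
$$
The viscosity $\nu=\nu_L\le1/L$ will be chosen below. Until then, $o(1)$ refers to $\nu\to0$ with $L$ fixed.

Consider a step of generation $n$. On $[t_0,t_0+\iota]$, compare $v_L$ with $V=\rho^l+X_t\phi$. In the $r$-neighbourhood of $A$, we have $|F'(V)|\lesssim|V|\lesssim\varepsilon$. Elsewhere $|\operatorname{div}F(V)|\le1$. Hence
$$
\int_{t_0}^{t_0+\iota}\|\operatorname{div}F(V)-\nu\Delta V\|_1\,dt\lesssim\iota(\varepsilon^2/\delta+1)+o(1)\lesssim\theta^2\mu+o(1).
$$
The noise cancels in $v_L-V$. By the pathwise parabolic $L^1$ estimate, $\|v_L-V\|_1$ increases by at most this amount.

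At time $t_0+\iota$, replace $V$ by $\rho^l\pm\phi_0$, using the sign of $X$. By (17) and (18), the expected $L^1$ cost is $\lesssim\theta^2\mu+\varepsilon e^{-1/\lambda}\lesssim\theta^2\mu$.

During the rest of the step there is no forcing. The viscous semigroup is an $L^1$ contraction, and it converges to $S_t$ on the two deterministic data $\rho^l\pm\phi_0$. Lemma 5 and (16) now give
$$
\mathbb E\|v_L(\text{end of step})-\rho^{l+1}\|_1\le\mathbb E\|v_L(t_0)-\rho^l\|_1+C\theta^2\mu+o(1).
$$

Adding and removing the background $n^{-2}\tau\chi_n$ costs $O(n^{-2}\tau)$. By (7), a whole slot therefore costs $O((\lambda_n+n^{-2})\tau_n)+o(1)$. Outside the slots, we compare $v_L$ directly with the target profile and use (15).

For fixed $L$ there are finitely many steps. Summing the errors gives, for $\tau_{n_0}\le t\le T$,
$$
\mathbb E\|v_L(t)-\tau_{n_0}\pi_{n_0}\|_1\le C\tau_{n_0}\sum_{n\ge n_0}(\lambda_n+n^{-2})+o(1).
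$$
Fix $n_0$ so large that the first term is at most $\tau_{n_0}/2$. Then choose $\nu_L$ so that the second is at most $\tau_{n_0}/2$. Define
$$
\Lambda(v)=\int_{\tau_{n_0}}^T\int_{\mathbb T^3}v(t,y,z)\operatorname{sgn}\pi_{n_0}(y)\,dx\,dt .
$$
Since $\|\pi_{n_0}\|_1=2$, we have
$$
\mathbb E\Lambda(v_L)\ge\tau_{n_0}^2\qquad\text{for every }L. \tag{20}
$$

### 5.3. Tightness

The sources and noise coefficients are uniformly bounded. As in (5), Itô's formula gives
$$
\sup_L\Big(\mathbb E\sup_t\|v_L(t)\|_p^p+\nu_L\,\mathbb E\int_0^T\|\nabla v_L\|_2^2\,dt\Big)<\infty,\qquad 2\le p<\infty. \tag{21}
$$

We use Panov's compactness theorem [19, Theorem 6]. Write $\Phi(u)=(u,F(u))$ and $T_{a,b}(u)=\max(a,\min(u,b))$. Under (9), the theorem states that a bounded sequence $u_j$ is precompact in $L^1_{\rm loc}$ if $\operatorname{div}_{t,x}\Phi(T_{a,b}(u_j))$ is precompact in $H^{-1}_{\rm loc}$ for all $a<b$. By truncation, the same conclusion holds for sequences bounded in $L^2$.

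For $\eta'\in C_c^\infty(\mathbb R)$ and $Q'=\eta'F'$, Itô's formula yields
$$
\partial_t\eta(v_L)+\operatorname{div}Q(v_L)=\nu_L\Delta\eta(v_L)+\Big[\eta'(v_L)f_L+\eta''(v_L)\big(\tfrac12\sigma_L^2-\nu_L|\nabla v_L|^2\big)\Big]+\partial_tZ_L^\eta, \tag{22}
$$
where $Z_L^\eta(t)=\int_0^t\eta'(v_L)\sigma_L\,dW$. We have $\mathbb E\|Z_L^\eta(t)-Z_L^\eta(s)\|_2^2\le C_\eta|t-s|$. Thus $Z_L^\eta$ is bounded in $L^2(\Omega;H^{1/4}(0,T;L^2))$.

Fix a countable family of such $\eta$ whose derivatives are dense in $L^1(\mathbb R)$, and fix $\epsilon>0$. By Markov's inequality, there are events $E_L$ of probability at least $1-\epsilon$ on which
$$
\|v_L\|_{L^2_{t,x}},\qquad\nu_L\|\nabla v_L\|_{L^2_{t,x}}^2,\qquad\|Z_L^\eta\|_{H^{1/4}_tL^2_x}
$$
are bounded independently of $L$, for every $\eta$ in the family. The last bound may depend on $\eta$.

Take any sequence $v_L(\omega_L)$ with $\omega_L\in E_L$ and $L\to\infty$. Along this sequence, the three terms on the right of (22) behave as follows.

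- The first tends to zero in $H^{-1}$.
- The second is bounded in $L^1$, hence precompact in $W^{-1,p}_{\rm loc}$ for $p>1$ close to $1$.
- The third is precompact in $H^{-1}_{\rm loc}$, because $\partial_t$ maps $H^{1/4}_tL^2_x$ boundedly into $H^{-3/4}_{\rm loc}$.

The left side is bounded in $W^{-1,\infty}$. By interpolation, it is precompact in $H^{-1}_{\rm loc}$.

If $\eta'\to\mathbf 1_{(a,b)}$ in $L^1$, then $(\eta,Q)$ converges uniformly to $\Phi\circ T_{a,b}$, up to constants. Panov's hypothesis follows. Hence the sequence has a subsequence converging in $L^1((0,T)\times\mathbb T^3)$.

For each $L$, also choose a compact set $\mathcal K_L\subset L^1$ with $\mathbb P(v_L\in\mathcal K_L)\ge1-\epsilon$. The set $\bigcup_L\big(\mathcal K_L\cap v_L(E_L)\big)$ is precompact, and its closure contains each $v_L$ with probability at least $1-2\epsilon$. The laws of $v_L$ are therefore tight in $L^1$.

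### 5.4. Two solutions

Apply Skorokhod's theorem to a subsequence of $(v_L,W,\sigma)$ in $L^1\times C([0,T])\times L^2$, and call the limit $(v,W,\sigma)$. The law of the last two components does not depend on $L$, so $\sigma$ remains the same functional of $W$.

Independence of future increments of $W$ from the past of $(v_L,W)$ passes to the limit. Thus $W$ is a Brownian motion for the usual augmentation of the filtration generated by the restrictions of $(v,W)$ to $[0,t]$. Backward time averages give a predictable representative of $v$. The moment bounds follow from (21) and Fatou's lemma.

Each $v_L$ satisfies (2) with coefficient $\sigma_L$ and the extra terms
$$
\nu_L\iint\eta(v_L)\Delta\varphi+\iint\eta'(v_L)f_L\varphi .
$$
The first tends to zero. The second tends to zero by (14), because $\eta'(v_L)\varphi$ converges strongly in $L^1$. The other Lebesgue integrals converge by strong convergence and (19).

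For the stochastic term we use [10, Lemma 2.1]: if Brownian motions converge uniformly in probability, and predictable integrands converge in probability in $L^2(0,T)$, then the indefinite Itô integrals converge in probability in $L^2(0,T)$. Here these integrals are constant near $T$, so their final values converge. Consequently $v$ is an entropy solution of
$$
dv+\operatorname{div}F(v)\,dt=\sigma\,dW,\qquad v(0)=0 .
$$
By (20) and uniform integrability, $\mathbb E\Lambda(v)\ge\tau_{n_0}^2>0$.

Now put
$$
\tilde v(t,y,z)=-v(t,y,-z).
$$
The components $F_1,F_2$ are odd, $F_3$ is even, and $\sigma$ is odd in $z$. Applying (2) for $v$ with $\eta(-\,\cdot)$ and $\varphi(t,y,-z)$ shows that $\tilde v$ is an entropy solution of the same problem, with the same $W$ and $\sigma$. But $\mathbb E\Lambda(\tilde v)=-\mathbb E\Lambda(v)<0$. Thus $v$ and $\tilde v$ have different laws.

### 5.5. Other domains

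For $d>3$, append the odd components $\vartheta^{11},\vartheta^{13},\dots$ to $F$. The analogue of (9) still holds. Extending all functions constantly in the new variables proves the theorem on $\mathbb T^d$.

For $\mathbb R^d$, regard $v_L,\sigma_L,f_L$ as periodic functions. Let $\zeta\in C_c^\infty(\mathbb R^d)$ be radial and equal to $1$ on the ball of radius $\sqrt d+T\|F'\|_\infty+2$. Let $v_L'$ solve the viscous equation on $\mathbb R^d$ with zero datum, source $\zeta f_L$ and coefficient $\zeta\sigma_L$.

In this ball, the forcing cancels in $v_L-v_L'$. Test the parabolic Kato inequality for $|v_L-v_L'|$ against a smooth nonincreasing cutoff function of $|x|+t\|F'\|_\infty$. The time and flux terms together are nonpositive, and the moment bounds control the viscous term. We obtain
$$
\sup_t\mathbb E\int_{[0,1]^d}|v_L-v_L'|\,dx\le C\nu_L .
$$
Hence (20) holds for $v_L'$ in the limit, with $\Lambda$ computed on $[0,1]^d$. The arguments of §§5.3–5.4 apply in $L^1_{\rm loc}$, and $\zeta\sigma$ is still odd in $z$. This proves Theorem 2. ∎
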